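# The preservativity logic of Heyting Arithmetic is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a finite semantics that is sound and complete for the $\Sigma_1$-preservativity logic of Heyting Arithmetic, with arbitrary nesting of the modality and arbitrary substitutions. Any of the variables may be restricted to $\Sigma_1$- or $\Pi_2$-sentences. It follows that the always provable formulas and the always true formulas are both decidable in elementary time. We also refute Iemhoff's conjecture that the system $\mathsf{iPH}$ axiomatizes the preservativity logic of $\mathsf{HA}$.

## 1. Introduction

Modal formulas are built from variables and $\bot$ by $\wedge,\vee,\to$ and a binary connective $\rhd$. We put $\Box A:=\top\rhd A$. There are three sorts of variables: unrestricted variables, $\Sigma$-variables and $\Pi$-variables. A *substitution* $*$ sends these to arbitrary, $\Sigma_1$- and $\Pi_2$-sentences of arithmetic, respectively. It commutes with the propositional connectives, and $(A\rhd B)^*$ is the arithmetization of Visser's *preservativity* relation:

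> for every $\Sigma_1$-sentence $S$, if $\mathsf{HA}\vdash S\to A^*$ then $\mathsf{HA}\vdash S\to B^*$.

Thus $(\Box A)^*$ expresses that $\mathsf{HA}$ proves $A^*$. Put
$$\Lambda_{\mathsf{HA}}=\{A:\mathsf{HA}\vdash A^*\text{ for all }*\},\qquad \Lambda_{\mathbb N}=\{A:\mathbb N\models A^*\text{ for all }*\}.$$

### Previous results

Visser [V] determined the valid formulas $A\rhd B$ with $A,B$ non-modal and all variables $\Sigma_1$. Ardeshir and Mojtahedi [AM] axiomatized and decided the fragment of $\Lambda_{\mathsf{HA}}$ with $\Box$ as the only modality and only $\Sigma$-variables. Visser and Zoethout [VZ] gave another proof, and Mojtahedi [M1] determined the corresponding fragment of $\Lambda_{\mathbb N}$. The strongest previous result is Mojtahedi's axiomatization and decision procedure for the $\Box$-fragment of $\Lambda_{\mathsf{HA}}$ with unrestricted variables [M2].

For the language with $\rhd$, Iemhoff [I] conjectured that the system $\mathsf{iPH}$ is complete. The conjecture is stated as open in [M2], and the logic is described as unknown in [VL].

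### New results

In Section 4 we define finite combinatorial objects called *certificates*.

**Theorem 1.** *Let $\Phi$ be a finite set of formulas that contains $\bot$ and is closed under subformulas, and let $t_0\subseteq\Phi$. The following are equivalent.*

1. *There is a substitution with $t_0=\{A\in\Phi:\mathbb N\models A^*\}$.*
2. *There is a certificate for $t_0$.*
3. *There is a certificate for $t_0$ with at most $2^{2^{c|\Phi|^2}}$ nodes, where $c$ is an absolute constant.*

*The values of the substitution can always be taken to be propositional combinations of $\Pi_2$-sentences.*

**Corollary 2.** *$\Lambda_{\mathsf{HA}}$ and $\Lambda_{\mathbb N}$ are decidable. Their complements are in $\mathrm{NTIME}(2^{2^{O(n^2)}})$.*

*Proof.* Let $\Phi$ consist of $\bot$ and the subformulas of $A$. Then $A\notin\Lambda_{\mathbb N}$ iff some $t_0$ omitting $A$ has a certificate within the bound. A certificate can be checked in time polynomial in its size and $2^{2^{|\Phi|}}$. Finally, $A\in\Lambda_{\mathsf{HA}}$ iff $\Box A\in\Lambda_{\mathbb N}$. ∎

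**Theorem 3.** *For an unrestricted variable $p$, the formula $\Box\neg\neg(p\rhd\bot)\to\Box(p\rhd\bot)$ belongs to $\Lambda_{\mathsf{HA}}$ but is not provable in $\mathsf{iPH}$.*

Our characterization is semantic; we do not give a list of axiom schemes to replace $\mathsf{iPH}$. The completeness theorems of [AM] and [M2] are not used.

Several ideas come from earlier work. Lemma 7 is a form of Smoryński's gluing construction [T], proved with de Jongh's translation as in [V]. Section 6.1 uses Solovay's method [S] with ranks in the style of Berarducci [Ber]. Section 6.2 is a variant of Ghilardi's passage from the extension property to projectivity [G], which is also central in [M2]. Lemma 4 adds provability clauses to modified realizability, in the spirit of Beeson [Bee].

## 2. Arithmetical tools

Let $\mathsf{HA}_n$ consist of a fixed finite fragment of $\mathsf{HA}$, adequate for arithmetization, and the axioms of $\mathsf{HA}$ with code at most $n$. Let $\mathsf{PA}_n$ be its classical closure. In arithmetical formulas, $\Box,\Box_n,\Box^c,\Box^c_n$ denote provability in $\mathsf{HA},\mathsf{HA}_n,\mathsf{PA},\mathsf{PA}_n$. Free variables under a box are replaced by their numerals. We identify $\mathsf{HA}$-equivalent formulas when naming complexity classes.

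We use the following standard facts [T, TD, V]. They are proved by primitive recursive operations on proofs, so *they are themselves provable in $\mathsf{PA}$*.

**(R)** For every $n$, $\mathsf{HA}\vdash\Box_n\varphi\to\varphi$ for sentences $\varphi$, and $\mathsf{PA}\vdash\Box^c_n\varphi\to\varphi$ for formulas $\varphi$.

**(N)** The negative translation $\varphi^g$ is classically equivalent to $\varphi$, and $\mathsf{PA}\vdash\varphi$ implies $\mathsf{HA}\vdash\varphi^g$. Moreover, $\mathsf{HA}$ proves $Z^g\leftrightarrow\neg\neg Z$ for $Z\in\Sigma_2$, and $P\to P^g$ for $P\in\Pi_2$.

**(F)** The Friedman translation $\varphi^E$ replaces each atomic $\alpha$, including $\bot$, by $\alpha\vee E$. If $\mathsf{HA}\vdash\varphi$ then $\mathsf{HA}\vdash\varphi^E$. For $S\in\Sigma_1$, $\mathsf{HA}\vdash S^E\leftrightarrow S\vee E$.

**(C)** If $P,Q$ are $\Pi_2$-formulas and $\mathsf{PA}\vdash P\to Q$, then $\mathsf{HA}\vdash P\to Q$. (For $Q=\forall x\,S(x)$, apply (N) and then (F) with $E=S(x)$.)

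**(J)** For a sentence $E$, the de Jongh translation $[E]_v$ fixes atomic formulas and commutes with $\wedge,\vee,\exists$. Its other clauses are
$$[E]_v(\varphi\to\psi):=([E]_v\varphi\to[E]_v\psi)\wedge\Box_v(E\to(\varphi\to\psi)),$$
$$[E]_v\forall x\varphi:=\forall x[E]_v\varphi\wedge\Box_v(E\to\forall x\varphi).$$
For $S\in\Sigma_1$ and $P\in\Pi_2$, $\mathsf{HA}$ proves
$$[E]_v\varphi\to\Box_v(E\to\varphi),\qquad [E]_vS\leftrightarrow S,\qquad [E]_vP\leftrightarrow P\wedge\Box_v(E\to P).$$
If $\mathsf{HA}_k\vdash\varphi$ and $n\ge k$, then $\mathsf{HA}\vdash[E]_n\varphi$. (The displayed properties follow by induction on formulas. The last assertion follows by induction on natural deductions: the first displayed property supplies the boxed conjunct in the introduction rules for $\to$ and $\forall$.)

By (R) and $\Sigma_1$-completeness, $\mathsf{HA}$ proves the known equivalence [LV]
$$\alpha\rhd\beta\ \leftrightarrow\ \forall n\,\Box(\Box_n\alpha\to\beta).$$
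We take its $\Pi_2$ right-hand side as the definition of $\alpha\rhd\beta$.

**Lemma 4.** *For $\Pi_2$-formulas $P,Q_1,\dots,Q_k$ there are $\Sigma_2$-formulas $Z_1(v),\dots,Z_k(v)$ such that:*

*(a) $\mathsf{PA}\vdash P\wedge Z_i(n)\to Q_i$ for all $i$ and $n$;*

*(b) if $\mathsf{HA}\vdash P\to\neg\bigwedge_i\neg Q_i$, then $\mathsf{PA}\vdash P\to\bigvee_iZ_i(n)$ for some $n$.*

*Both assertions are provable in $\mathsf{PA}$, uniformly in numerals substituted for any of the free variables.*

*Proof.* Write $P=\forall x\exists y\,R$ and $Q_i=\forall x\exists y\,R_i$, with decidable matrices free of $\vee$ and $\exists$. Write $e\cdot x$ for Kleene application and $\boxtimes_v\varphi$ for $\Box^c_v(P\to\varphi)$. Put
$$Z_i(v):=\exists e\,\big(\boxtimes_v\forall x\,(e\cdot x{\downarrow})\ \wedge\ \forall x\forall y\,(e\cdot x\simeq y\to R_i(x,y))\big).$$
Part (a) follows from (R).

Under the hypothesis of (b), the soundness of modified realizability [T, §3.4] gives a proof, in the neutral finite-type arithmetic $\mathsf{N\text{-}HA}^\omega$, of
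$$\forall f\,\Big(\forall x\,R(x,fx)\to\neg\bigwedge_i\forall g\,\neg\forall x\,R_i(x,gx)\Big).\tag{1}$$
We interpret this proof in $\mathsf{PA}+P$. Application is Kleene application and equality is equality of indices. The domain $T_0$ consists of all numbers, and
$$T_{\alpha\to\beta}(e):=B(e)\wedge\boxtimes_nB(e),\quad\text{where } B(e):=\forall x\,(T_\alpha(x)\to e\cdot x{\downarrow}\wedge T_\beta(e\cdot x)).$$

For large $n$, $\mathsf{PA}_n$ proves $T_\alpha(x)\to\boxtimes_nT_\alpha(x)$ for the finitely many types involved. So whenever $\mathsf{PA}_n+P$ derives $\varphi$ from hypotheses of the form $T_\alpha(x)$, it also derives $\boxtimes_n\varphi$ from them. Consequently, to prove $T_{\alpha_1\to\dots\to\alpha_j\to\beta}(e)$ it suffices to prove in $\mathsf{PA}_n+P$ that, for $x_1,\dots,x_j$ in the respective domains, the successive applications in $e\cdot x_1\cdots x_j$ are defined and the result is in $T_\beta$.

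This applies to the usual indices of the successor and the combinators. For each of the finitely many recursors used, it requires one induction. That induction is the instance $v=n$ of an induction axiom with a free variable $v$, and this axiom does not depend on $n$. Choose $n$ so large that $\mathsf{PA}_n$ contains these axioms. Then all constants in the proof of (1) lie in their domains, so $\mathsf{PA}+P$ proves the interpretation of (1).

The index of $x\mapsto\mu y\,R(x,y)$ lies in $T_{0\to0}$ by the same criterion. Taking it for $f$, we obtain
$$\mathsf{PA}+P\vdash\bigvee_i\exists e\,\big(T_{0\to0}(e)\wedge\forall x\,R_i(x,e\cdot x)\big).$$
This gives $\bigvee_iZ_i(n)$. All the proof transformations used are primitive recursive. ∎

## 3. Models over a base

All extensions of structures are understood to preserve $\Delta_0$-formulas. We write $N\prec_1N'$ for a $\Sigma_1$-elementary extension. We write $\Sigma_1(N)$ and $\Pi_1(N)$ for the sets of $\Sigma_1$- and $\Pi_1$-sentences, with constants from $N$, that are true in $N$. Theories are intuitionistic and deductively closed unless stated otherwise. A theory is *prime* if it is consistent and has the disjunction property.

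A *base* is a model $I$ of the $\Pi_2$-consequences of $\mathsf{PA}$. The union of a chain of models of $\mathsf{PA}$ is a base. In any language with constants for $I$, and possibly further constants, put
$$H_I:=\{\varphi(\vec c,\vec a):\ I\models\Box\,\forall\vec z\,\varphi(\vec c,\vec z)\}.$$
Here $\varphi$ is a standard formula, $\vec c$ lies in $I$, and $\vec a$ lists distinct constants outside $I$.

The assertions about proofs in Section 2 are $\Pi_2$ and provable in $\mathsf{PA}$, so they hold in $I$. Hence $H_I$ is a theory containing $\mathsf{HA}$ and $\Sigma_1(I)$, and it is closed under generalization on constants outside $I$. By (N), its classical closure is obtained by replacing $\Box$ with $\Box^c$. **Thus (R), (N), (F), (C), (J) and Lemma 4 apply to $H_I$ and its classical closure, with the indices $k,n$ ranging over $I$.**

We say that $N$ is *over* $I$ if $I\subseteq N$ and $N\models H_I$. Then $N\models\mathsf{PA}$, and $N$ is over every base contained in $I$. By (R), $N$ satisfies $\Box_n^c\varphi\to\varphi$, with parameters, for all $n\in I$. We write $N\models\Box_I\varphi$ if $N\models\Box_n\varphi$ for some $n\in I$.

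**Lemma 5.** *Let $N$ be over $I$.*

*(a) For a sentence $\varphi$ without constants, $H_I+\Sigma_1(N)\vdash\varphi$ iff $N\models\Box_I\varphi$.*

*(b) If $H_I+\Sigma_1(N)$ classically proves $\varphi(\vec a)$, then $N\models\Box^c_n\varphi(\vec a)$ for some $n\in I$.*

*Proof.* Suppose $(S\to\varphi)\in H_I$ with $S\in\Sigma_1(N)$. The corresponding proof in $I$ is an $\mathsf{HA}_n$-proof for some $n\in I$, and it remains one in $N$. Since $N\models\Box_nS$, we get $N\models\Box_n\varphi$. The converse follows from (R). Part (b) is proved like the first implication. ∎

**Lemma 6.** *(a) If $I\models\alpha\rhd\beta$, $N$ is over $I$, and $N\models\Box_I\alpha$, then $N\models\Box_I\beta$.*

*(b) If $M\models\mathsf{PA}+\neg(\alpha\rhd\beta)$, there is $N$ over $M$ with $N\models\Box_M\alpha$, $N\not\models\Box_M\beta$ and $N\models\Box\beta$.*

*Proof.* (a) We have $(\Box_n\alpha\to\beta)\in H_I$ for all $n\in I$. Apply Lemma 5(a).

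(b) Choose $n\in M$ with $M\models\neg\Box(S\to\beta)$, where $S=\Box_n\alpha$. It suffices to show that $H_M+S+\Box\beta+\{\neg\Box_k\beta:k\in M\}$ is classically consistent. If it is not, (C) and (R) give $M\models\Box(S\wedge\Box\beta\to\beta)$. Since $S\to\Box S$ is provable,
$$M\models\Box\big(\Box(S\to\beta)\to(S\to\beta)\big).$$
By Löb's theorem, this contradicts the choice of $n$. ∎

### Types and fans

Fix $\Phi$ as in Theorem 1. Let $\Phi_\Sigma$ be the set of its $\Sigma$-variables. Let $\Phi_\Pi$ be the set of its $\Pi$-variables and its formulas of the form $A\rhd B$.

A *type* is a set $t\subseteq\Phi$ that omits $\bot$, contains a conjunction from $\Phi$ iff it contains both conjuncts, and contains a disjunction from $\Phi$ iff it contains a disjunct. Let $U$ be a set of types, with the convention $\bigcap\emptyset=\Phi$. For $\sigma\subseteq\Phi_\Sigma$ and $\rho\subseteq\Phi_\Pi$, a type $t$ is a *$(\sigma,\rho)$-predecessor of $U$* if
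$$t\subseteq\bigcap U,\qquad t\cap\Phi_\Sigma=\sigma,\qquad t\cap\Phi_\Pi=\rho\cap\bigcap U,$$
and, for each implication $A\to B$ in $\Phi$,
$$(A\to B)\in t\iff (A\to B)\in\bigcap U\ \text{ and }\ (A\notin t\text{ or }B\in t).$$

A *fan* is a family $d$ of subsets of $\Phi_\Pi$ with a greatest member $\max d$. A *face* of $d$ is the intersection of a nonempty subfamily.

Now fix a substitution $*$. For a model or theory $X$, let $\sigma(X)$ and $\rho(X)$ be the sets of $A\in\Phi_\Sigma$ and $A\in\Phi_\Pi$, respectively, for which $A^*$ holds in $X$. The type of a prime theory $\Gamma$ is $\{A\in\Phi:A^*\in\Gamma\}$. For $N$ over $I$ put
$$K(I,N):=\{\text{types of prime theories containing }H_I+\Sigma_1(N)\},$$
$$D(I,N):=\{\rho(N'):N\prec_1N',\ N'\text{ over }I\}.$$
Since $\Pi_2$-sentences pass downward along $\prec_1$, the family $D(I,N)$ is a fan with greatest member $\rho(N)$. By Lemma 5(a),
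$$t\in K(I,N)\iff N\not\models\Box_I\Big(\bigwedge t^*\to\bigvee(\Phi\setminus t)^*\Big),\tag{2}$$
$$A\in\bigcap K(I,N)\iff N\models\Box_IA^*.\tag{3}$$
The set $K(I,N)$ can only shrink as $I$ or $N$ grows, and $D(I,N)$ can only shrink as $I$ grows.

**Lemma 7 (gluing).** *If $\rho$ is a face of $D(I,N)$ and $U\subseteq K(I,N)$, then $K(I,N)$ contains a $(\sigma(N),\rho)$-predecessor of $U$.*

*Proof.* Write $\rho=\bigcap_j\rho(N_j)$, where $N\prec_1N_j$ and $N_j$ is over $I$. Let $Q_1,\dots,Q_k$ list $(\Phi_\Pi\setminus\rho)^*$. We claim that
$$H_I+\Sigma_1(N)+\Pi_1(N)+\rho^*+\{\neg Q_1,\dots,\neg Q_k\}$$
is intuitionistically consistent.

Otherwise $H_I\vdash P\to\neg\bigwedge_i\neg Q_i$ for a $\Pi_2$-sentence $P$ that is true in $N$ and in every $N_j$. By Lemma 4(b), $N\models Z_i(n)$ for some $i$ and some $n\in I$. This $\Sigma_2$-sentence holds in every $N_j$. By Lemma 4(a), so does $Q_i$, contrary to the choice of the $Q_i$. This proves the claim.

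Take a maximal consistent extension $m$ of this theory. Its $\Sigma_1$-sentences are exactly $\Sigma_1(N)$, and $\rho(m)=\rho$. Membership in $m$ obeys the classical truth tables for the propositional connectives.

Put $E=\bigwedge(\bigcap U)^*$. If $A\in\bigcap U$, then $\Box_n(E\to A^*)\in m$ for all $n\in I$. If $A\in\Phi\setminus\bigcap U$, this holds for no $n\in I$, by Lemma 5(a) and $U\subseteq K(I,N)$.

Fix an ultrafilter on $I$ containing all nonempty final segments, and put
$$\Gamma:=\{\varphi:[E]_n\varphi\in m\text{ for almost all }n\in I\}.$$
In the translation, constants are treated as free variables. By (J), $\Gamma$ contains $H_I$ and has the same $\Sigma_1$-sentences as $m$. It is closed under modus ponens and is prime. So its type $t$ belongs to $K(I,N)$, and $t\cap\Phi_\Sigma=\sigma(N)$.

The implication $[E]_n\varphi\to\Box_n(E\to\varphi)$ gives $t\subseteq\bigcap U$. The formula for $[E]_nP$ gives $t\cap\Phi_\Pi=\rho\cap\bigcap U$. The definition of $[E]_n(\varphi\to\psi)$ gives the condition on implications. ∎

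**Lemma 8 (pruning).** *Let $t\in K(I,N)$. There are $N'\supseteq N$ over $I$, a face $\rho$ of $D(I,N')$, and a set $U$ of types properly containing $t$, such that $U\cup\{t\}\subseteq K(I,N')$ and $t$ is a $(\sigma(N'),\rho)$-predecessor of $U$.*

*Proof.* Put $E=\bigvee(\Phi\setminus t)^*$. In the language with constants for $N$, let $\Gamma\supseteq H_I+\Sigma_1(N)+t^*$ be a maximal theory not containing $E$. It is prime and has type $t$. For every sentence $\varphi$, it contains $\varphi$ or $\varphi\to E$.

By (F), $m:=\{\varphi:\varphi^E\in\Gamma\}$ is therefore a maximal consistent theory. It contains $H_I$ and has the same $\Sigma_1$-sentences as $\Gamma$. By (N), $\{\varphi:\varphi^g\in m\}$ is a complete consistent classical theory containing $H_I$. Let $N'$ be a model of it. Then $N'$ extends $N$, is over $I$, agrees with $\Gamma$ on $\Sigma_1$-sentences, and satisfies $\rho(m)\subseteq\rho(N')$. Put $\rho=\rho(m)$.

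*The set $\rho$ is a face of $D(I,N')$.* It suffices to show, for each $Q\in\Phi_\Pi\setminus\rho$, that $H_I+\Pi_1(N')+\rho^*+\neg Q^*$ is classically consistent. If it is not, (C) gives
$$H_I\vdash\bigwedge\rho^*\wedge\pi(\vec b)\to Q^*$$
for some $\pi(\vec b)\in\Pi_1(N')$, where $\vec b$ lists the constants outside $N$. Put $Z=\exists\vec z\,\pi(\vec z)$. By generalization, $H_I\vdash\bigwedge\rho^*\wedge Z\to Q^*$. Since $N'\models Z$, (N) gives $\neg\neg Z\in m$, so $Z\in m$. Thus $Q^*\in m$, a contradiction.

Let $U$ be the set of types of prime extensions of $\Gamma+E$. These types properly contain $t$. By (2) and (R), they and $t$ belong to $K(I,N')$. For $A\in\Phi$ we have $A\in\bigcap U$ iff $(E\to A^*)\in\Gamma$.

For $P=\forall x\,S(x)$ with $S\in\Sigma_1$, the sentence $P^E$ is equivalent to $\forall x(S(x)\vee E)$. So $P$ is equivalent to $P^E\wedge(E\to P)$. This gives $t\cap\Phi_\Pi=\rho\cap\bigcap U$.

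Finally, suppose $(A\to B)\in\bigcap U$ and $A\notin t$. Then $A^*$ is a disjunct of $E$, so $(A\to B)\in t$. The remaining requirements are immediate. ∎

For the next lemma, suppose that $\Phi$ contains no occurrence of $\rhd$ and no unrestricted variable. A *tree over $(I,N)$* is a finite tree whose nodes $k$ carry models $N_k\supseteq N$ over $I$, increasing along the tree, and faces $f_k$ of $D(I,N_k)$. We make it a Kripke model as follows. A $\Sigma$-variable holds at $k$ iff it belongs to $\sigma(N_k)$. A $\Pi$-variable holds at $k$ iff it belongs to $f_{k'}$ for all $k'\ge k$.

**Lemma 9.** *For such $\Phi$ and $A\in\Phi$, we have $N\models\Box_IA^*$ iff the root of every tree over $(I,N)$ forces $A$.*

*Proof.* For such $\Phi$, a $(\sigma,\rho)$-predecessor of $U$ is unique if it exists, by induction on formulas. The type forced at $k$ is the $(\sigma(N_k),f_k)$-predecessor of the set of types forced at its children. By Lemma 7 and induction from the leaves, it belongs to $K(I,N_k)\subseteq K(I,N)$.

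Conversely, Lemma 8 and induction on $|\Phi\setminus t|$ show that every $t\in K(I,N)$ is the type forced at the root of some tree over $(I,N)$. Now use (3). ∎

## 4. Certificates

Return to an arbitrary $\Phi$. A *certificate for $t_0$* is a finite tree $(T,\le)$ with the data below. Its root $o$ is both a *state* and a *gate*, and every other node is exactly one of the two. All children of gates are states.

* Each state $x$ has a set $\sigma(x)\subseteq\Phi_\Sigma$ and a nonempty set $F(x)$ of fans. The *faces of $x$* are the faces of these fans. Put $\rho(x)=\bigcup_{d\in F(x)}\max d$. At the root we require $F(o)=\{\{\rho(o)\}\}$.
* The gates among the children of a state $x\ne o$ are indexed by the triples $(x,d,\rho)$ with $\rho\in d\in F(x)$, one gate for each triple. For such a gate $g$ put $\rho(g)=\rho$.
* Each state $x$ has an *anchor* $a(x)\in T$, and $a(o)=o$. If the parent of $x$ is a gate, then $a(x)$ is that gate. If the parent is a state $x'$, then $a(x)\le a(x')$.
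* For each state $x$ and each node $y\le a(x)$ there is a set $K(y,x)$ of types.

We require the following, whenever the sets $K(\cdot,\cdot)$ mentioned are defined.

**(C0)** $t_0\in K(o,o)$, and $t_0$ is a $(\sigma(o),\rho(o))$-predecessor of $\emptyset$.

**(C1)** If $x\le x'$, then $\sigma(x)\subseteq\sigma(x')$. If also $y\le y'$, then $K(y',x')\subseteq K(y,x)$.

**(C2)** For every face $\rho$ of $x$ and every $U\subseteq K(y,x)$, the set $K(y,x)$ contains a $(\sigma(x),\rho)$-predecessor of $U$.

**(C3)** For every $t\in K(y,x)$ there are a state $x'\ge x$, a face $\rho$ of $x'$, and a set $U$ of types properly containing $t$, such that:

* $x'\ne o$, $a(x')=y$, and all nodes from $x$ to $x'$ are states;
* $U\cup\{t\}\subseteq K(y,x')$, and $t$ is a $(\sigma(x'),\rho)$-predecessor of $U$.

**(C4)** If $(A\rhd B)\in\rho(y)$ and $A\in\bigcap K(y,x)$, then $B\in\bigcap K(y,x)$.

**(C5)** If $g$ is a gate and $(A\rhd B)\in\Phi\setminus\rho(g)$, then $g$ has a child $z$ with $A\in\bigcap K(g,z)$ and $B\notin\bigcap K(g,z)$.

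Informally, nodes stand for bases, and a state $x$ also stands for a model over the base $a(x)$.

## 5. From a substitution to a certificate

We prove (1)⇒(3) of Theorem 1. We build a tree with a base $I_y$ at each node and a model $N_x$ over $I_{a(x)}$ at each state. The bases increase along branches, and $I_y\subseteq N_x\subseteq I_{y'}$ whenever $y\le x<y'$. We set
$$\sigma(x)=\sigma(N_x),\qquad K(y,x)=K(I_y,N_x).$$
Call an extension $N'$ of $N_x$ *similar* if it is over $I_{a(x)}$, $\sigma(N')=\sigma(x)$, and $K(I_y,N')=K(y,x)$ for all $y\le a(x)$.

At the root, put $I_o=N_o=\mathbb N$ and $\rho(o)=\rho(\mathbb N)$. The other states are of two kinds.

**Transient states.** A transient state $x$ is specified by an anchor and a model $N_x$. We put $I_x=N_x$ and $F(x)=\{D(I_{a(x)},N_x)\}$.

**Stable states.** If $x$ is the root or a transient state, we give it one stable child $z$, with $a(z)=a(x)$. For a similar extension $N$ of $N_x$, let
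$$\mathcal F(N)=\{D(I_{a(x)},N'):N'\supseteq N\text{ is similar}\}.$$
This finite nonempty set can only shrink as $N$ grows. Choose a similar $N^0$ that minimizes it, and put $F(z)=\mathcal F(N^0)$. Then $\mathcal F(N)=F(z)$ for every similar $N\supseteq N^0$.

Hence there is a chain $N^0\subseteq N^1\subseteq\cdots$ of similar models in which every $d\in F(z)$ occurs infinitely often as $D(I_{a(x)},N^i)$. Let $I_z$ be its union. For $Q\in\rho(z)$, the $\Pi_2$-sentence $Q^*$ holds in infinitely many $N^i$, so it holds in $I_z$.

By compactness, let $N_z\supseteq I_z$ satisfy every sentence with constants from $I_z$ that holds in all sufficiently late $N^i$. By (2), $N_z$ is similar. Thus $z$ has the same $\sigma$ and the same sets $K$ as $x$.

**Transient children of a stable state $z$.** For each $y\le a(z)$ and $t\in K(y,z)$, apply Lemma 8 to $I_y,N_z,t$, obtaining $N'$. If $y=a(z)$ and $N'$ is similar, then $D(I_y,N')\in F(z)$, so $z$ itself witnesses (C3) for $t$. Otherwise, add a transient child of $z$ with anchor $y$ and model $N'$. This child witnesses (C3) for $t$.

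**Gates.** Let $x\neq o$ be a state and $\rho\in d\in F(x)$. Choose a similar extension $N_d$ of $N_x$ with $D(I_{a(x)},N_d)=d$. For the gate $g=(x,d,\rho)$, choose a model $I_g\supseteq N_d$ of $\mathsf{PA}$ with $\rho(I_g)=\rho$.

For every gate $g$, including $o$, and every $(A\rhd B)\in\Phi\setminus\rho(g)$, add a transient child with anchor $g$. Its model is given by Lemma 6(b), applied to $I_g,A^*,B^*$. Call these children *witnesses*.

**The conditions.** (C0) holds because the theory of $\mathbb N$ is prime and has type $t_0$. (C1) follows from monotonicity. (C2) follows from Lemma 7 applied to $I_y$ and $N_d$, since $d\subseteq D(I_y,N_d)$; at the root, use $\mathbb N$ in place of $N_d$. (C3) was arranged at stable states, and the other states inherit it from their stable child. (C4) follows from $I_y\models\rho(y)^*$, Lemma 6(a) and (3). The witnesses give (C5).

**The size.** Let $n=|\Phi|$. A witness for $A\rhd B$ satisfies $\Box B^*$. The model at its parent gate does not, since $\Box B^*$ implies $A^*\rhd B^*$. As $\Sigma_1$-sentences persist, a branch contains at most $n$ witnesses. It therefore contains at most $n+1$ maximal blocks of consecutive non-root states.

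Suppose that $h$ nodes lie below such a block. All anchors in the block are among them. So, in the block,
$$w(x):=|\Phi_\Sigma\setminus\sigma(x)|+\sum_{y\le a(x)}\big(1+|K(y,x)|\big)\le n+h(1+2^n).$$
Transient and stable states alternate in the block. The number $w$ is unchanged from a transient state to its stable child. It strictly decreases from a stable state to a transient child. So the block has length $O(2^nh)$, and the height of the tree is $2^{O(n^2)}$.

A node of height $h$ has $O(2^n(2^{2^n}+h))$ children. Hence the construction terminates, with $2^{2^{O(n^2)}}$ nodes. ∎

## 6. From a certificate to a substitution

Since (3)⇒(2) is trivial, it remains to prove (2)⇒(1). Fix a certificate for $t_0$.

### 6.1 A Solovay process

A *position at $x$* is a triple $\xi=(x,d,e)$, where $x$ is a state, $d\in F(x)$ and $e\subseteq\Phi$. We define a primitive recursive process that moves between positions, starting at $\xi_0=(o,\{\rho(o)\},t_0)$. It maintains a *rank* $r$, initially $0$. It assigns a *threshold* $\tau_y$ to each node $y$ that it reaches, with $\tau_o=0$. By the recursion theorem, its definition may use the sentences $L_{\xi,\rho}$ and $L_\xi^+$ below, which describe its own behaviour.

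Let $\mathrm{Div}(j)$ be the $\Pi_1$-formula "program $j$ never halts". At position $\xi=(x,d,e)$ and rank $r$, a *request for $\rho$* is a coded triple $(\rho,j,q)$ such that $\rho\in d\setminus\{\max d\}$ and $q$ is a $\mathsf{PA}_r$-proof of
$$\mathrm{Div}(j)\to\neg L_{\xi,\rho}.$$
The request is *true* if $\mathrm{Div}(j)$ holds. The *current* request at time $i$ is the least request $\le i$ whose program has not halted within $i$ steps, if there is one.

The sentences are as follows.

* $L_\xi$ says that from some time on the process is at $\xi$ and makes no move.
* For $\rho\in d\setminus\{\max d\}$, $L_{\xi,\rho}$ says that $L_\xi$ holds and that, from some time on, one fixed request for $\rho$ is current.
* $L^+_\xi=L_{\xi,\max d}$ says that $L_\xi$ holds and none of the other $L_{\xi,\rho}$ holds.

The sentences in the first two items are $\Sigma_2$. Provably in $\mathsf{PA}$, once the moves have stopped, a request is eventually always current iff it is the least true request. So $L_\xi^+$ says that $L_\xi$ holds and there is no true request at the final rank.

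At each time some gates are *open*, each with an *opening time*.

* At $\xi_0$, the gate $o$ is open, with opening time $0$.
* At $(x,d,e)$ with $x\ne o$, the gate $(x,d,\max d)$ is open. Its opening time is the time of the most recent move.
* If a request for $\rho$ is current, then $(x,d,\rho)$ is also open. Its opening time is the earliest time since which that request has been continuously current with no intervening move.

For $x\ne o$, let $a(x)^+$ be the child of $a(x)$ on the path to $x$. At time $i\geq1$, in state $x$, the following moves to a position $\xi'$ at a state $x'$ are possible. Each requires a proof with code at most $i$.

**(M1)** The state $x'$ is a child of an open gate $g$ with opening time $b$, and there is a $\mathsf{PA}_i$-proof of $\neg(L^+_{\xi'}\wedge\tau_g=b)$. Set $\tau_g=b$, $\tau_{x'}=i$ and $r=i$.

**(M2)** We have $x\ne o$, the state $x'$ is a child of $x$, and there is a $\mathsf{PA}_k$-proof of $\neg L^+_{\xi'}$, where $k=\tau_{a(x')^+}$. Set $\tau_{x'}=i$ and $r=k$.

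**(M3)** We have $x'=x\ne o$ and $r>0$, and there is a $\mathsf{PA}_{r-1}$-proof of $\neg L^+_{\xi'}$. Decrease $r$ by one. Here $\xi'$ may be the present position.

If any move is possible, the process makes the first one in a fixed order.

Moves (M1) and (M2) go up a finite tree, and (M3) decreases the rank. So $\mathsf{PA}$ proves that there are finitely many moves, and that exactly one $L_{\xi,\rho}$ holds. It also proves that thresholds are weakly increasing along the path, and that
$$r\le\tau_{a(x)^+}\quad\text{whenever the current state }x\text{ is not }o.\tag{4}$$

A model of $\mathsf{PA}$ is *at* its final position and final state. In any extension, the process has the same history at all times belonging to the smaller model.

Introduce auxiliary $\Sigma$-variables $s_x$ for states $x$, and auxiliary $\Pi$-variables $\pi_Q$ for $Q\in\Phi_\Pi$ and $\varepsilon_A$ for $A\in\Phi$. Write
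$$\rho\oplus e=\{\pi_Q:Q\in\rho\}\cup\{\varepsilon_A:A\in e\}.$$
Define a substitution $\circ$ on these variables. The sentence $s_x^\circ$ says that the process visits $x$. The others are $\Pi_2$-sentences such that, provably in $\mathsf{PA}$,
$$\pi_Q^\circ\leftrightarrow\bigvee\{L_{\xi,\rho}:Q\in\rho\},\qquad\varepsilon_A^\circ\leftrightarrow\bigvee\{L_{(x,d,e)}:A\in e\}.$$
Such sentences exist because the negations of the right-hand sides are $\Sigma_2$ in $\mathsf{PA}$. For $\pi_Q$, the negation is the disjunction of the $L_\xi$ with $Q\notin\max d$ and the $L_{\xi,\rho}$ with $Q\in\max d\setminus\rho$. In the rest of Section 6, the fans $D(I,N)$ and the trees over $(I,N)$ refer to the auxiliary variables and to $\circ$.

Let $N$ be over $I$ and at state $x$. The *level of $I$ in $N$* is the greatest $y\le x$ such that $\tau_y\le n$ for some $n\in I$. We write $k>I$ if $k$ exceeds every element of $I$.

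**Lemma 10.** *Let $N$ be over $I$ and at $\xi=(x,d,e)$, with final rank $r$. Let $y$ be the level of $I$ in $N$.*

*(a) If $x\ne o$, then $r>I$. In every case $y\le a(x)$, and the level of $I$ is $y$ in every extension of $N$ over $I$.*

*(b) $D(I,N)\subseteq\{\rho\oplus e:\rho\in d\}$, with equality if $N\models L_\xi^+$.*

*(c) Suppose that $x'=x\ne o$, or that the state $x'$ is a child of $x$ with $y\le a(x')$. Then for every position $\xi'$ at $x'$, some extension of $N$ over $I$ satisfies $L^+_{\xi'}$.*

*Proof.* (a) Suppose $x\ne o$ and $r\le n\in I$. Then $N$ satisfies reflection for $\mathsf{PA}_r$. If $N\models L_\xi^+$, the proof that triggered the last move refutes a sentence true in $N$. Otherwise $N\models L_{\xi,\rho}$ for some $\rho\ne\max d$, and the least true request yields $\neg L_{\xi,\rho}$. Both cases are impossible, so $r>I$.

By (4), $\tau_{a(x)^+}>I$. This gives $y\le a(x)$, and shows that the level cannot change in an extension. If $x=o$, then $y=o$, and any move in an extension occurs after all times in $N$. So the level remains $o$.

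(b) A $\Sigma_1$-elementary extension has the same final position, which gives the inclusion. Suppose $N\models L_\xi^+$ and $\rho\in d\setminus\{\max d\}$. It suffices to show that $H_I+\Pi_1(N)+L_{\xi,\rho}$ is classically consistent. If it is not, then Lemma 5(b) and the universality of $\mathrm{Div}$ give $j\in N$ and $n\in I$ with
$$N\models\mathrm{Div}(j)\wedge\Box_n^c(\mathrm{Div}(j)\to\neg L_{\xi,\rho}).$$
Since $n<r$, there is a true request, contrary to $L_\xi^+$.

(c) No move is possible at late times in $N$. Hence $N\models\neg\Box^c_n\neg L^+_{\xi'}$ for all $n\in I$. For $x=o$ this follows from (M1). For $x'=x$ it follows from (M3) and $r-1>I$. In the remaining case it follows from (M2), because $y<a(x')^+\le x$ gives $\tau_{a(x')^+}>I$. By Lemma 5(b), $H_I+\Sigma_1(N)+L^+_{\xi'}$ has a model. ∎

Taking $I=N=\mathbb N$ in (a) shows that **in $\mathbb N$ the process never moves**.

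### 6.2 Defining the unrestricted variables

Consider any Kripke model for the auxiliary variables on a finite tree. Let $\mathrm{val}(k)$ be the set of variables forced at $k$, and write its $\Pi$-part as $\rho[k]\oplus e[k]$. Starting from the leaves, we assign a set $t[k]\subseteq\Phi$ to each node. Put $U[k]=\{t[k']:k'>k\}$. Call $\ell(k)=(\mathrm{val}(k),t[k])$ the *label* of $k$, and order labels by componentwise inclusion.

**(T1)** If the labels at nodes strictly above $k$ have a least member, and it has the form $(\mathrm{val}(k),t)$, put $t[k]=t$.

**(T2)** Otherwise, let $x$ be the greatest state with $s_x\in\mathrm{val}(k)$. Let $y\le a(x)$ be greatest such that $K(y,x)$ contains a $(\sigma(x),\rho[k])$-predecessor of $U[k]$. Put $t[k]=e[k]$ if $e[k]$ is such a predecessor in $K(y,x)$. If it is not, take the first such predecessor in a fixed order.

**(T3)** If the required $x$ or $y$ does not exist, put $t[k]=\emptyset$.

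Labels are monotone along the tree. Moreover, $\ell(k)=f(\mathrm{val}(k),\{\ell(k'):k'>k\})$ for a fixed function $f$.

**Lemma 11.** *For every $A\in\Phi$ there is an intuitionistic propositional formula in the auxiliary variables that, in all these models, is forced at exactly the nodes $k$ with $A\in t[k]$.*

*Proof.* Call a property of nodes *definable* if, uniformly in all models, it is a classical Boolean combination of properties "$k$ forces $B$". If $X$ is definable, then "all $k'\ge k$ satisfy $X$" is expressed by a single intuitionistic formula. To see this, put $X$ in conjunctive normal form and read each clause as an implication from a conjunction to a disjunction. Since "$A\in t[k]$" is upward closed, it suffices to show that each property "$\ell(k)=\lambda$" is definable.

Let $G_j$ be the set of nodes $k$ such that no chain of nodes $\ge k$ carries more than $j$ distinct labels. It is upward closed. We have $G_0=\emptyset$, and $G_j$ contains every node once $j$ reaches the number of possible labels. We prove by induction on $j$ that "$k\in G_j$ and $\ell(k)=\lambda$" is definable for every $\lambda$.

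Assume this for $j$. Let $V(k)$ be the set of labels of nodes $k'\ge k$ in $G_j$. Call $k\notin G_j$ *settled* if $V(k')=V(k)$ for all $k'\ge k$ outside $G_j$. Each possible value of $V(k)$ is a definable property of $k$, and so is being settled.

For $k\notin G_j$ and $\lambda=(v,t)$, we claim that $k$ lies in $G_{j+1}$ and has label $\lambda$ iff the following definable conditions hold:

1. every $k'\ge k$ outside $G_j$ has valuation $v$;
2. every member of $V(k)$ is $\ge\lambda$;
3. $f(v,V(k'))=\lambda$ for every settled $k'\ge k$.

Suppose $k\in G_{j+1}\setminus G_j$ has label $\lambda$. Then every $k'\ge k$ outside $G_j$ has label $\lambda$, since otherwise a chain starting at $k$ would carry $j+2$ labels. This gives condition 1, and monotonicity gives condition 2. A settled $k'\geq k$ lies below a node $k''$ that is maximal outside $G_j$, and $V(k'')=V(k')$. Thus $\lambda=\ell(k'')=f(v,V(k'))$, which is condition 3.

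Conversely, assume the three conditions. The nodes $\ge k$ that are maximal outside $G_j$ are settled, so they have label $\lambda$. By conditions 1 and 2 and rule (T1), this label propagates downward to all nodes $\ge k$ outside $G_j$. Hence $\ell(k)=\lambda$ and $k\in G_{j+1}$. ∎

We now define a translation $\theta$ from $\Phi$ to non-modal formulas in the auxiliary variables. It commutes with $\bot,\wedge,\vee,\to$. For an unrestricted variable $p$, let $\theta(p)$ be the formula given by Lemma 11. For $s\in\Phi_\Sigma$ and $Q\in\Phi_\Pi$, put
$$\theta(s)=\bigvee\{s_x:s\in\sigma(x)\},\qquad\theta(Q)=\pi_Q.$$
Write $\widehat A$ for the arithmetical sentence $\theta(A)^\circ$.

### 6.3 Verification

**Lemma 12.** *Let $N$ be over $I$ and at state $x$, and let $y$ be the level of $I$ in $N$.*

*(a) At every node $k$ of a tree over $(I,N)$, we have $t[k]\in K(y,x)$ and $t[k]=\{A\in\Phi:k\Vdash\theta(A)\}$.*

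*(b) Every $t\in K(y,x)$ is $t[k]$ for the root $k$ of some tree over $(I,N)$.*

*(c) For $A\in\Phi$, $N\models\Box_I\widehat A$ iff $A\in\bigcap K(y,x)$.*

*Proof.* (a) Let $N_k$ be at state $x_k$. These states lie above $x$ and increase along the tree, and $k\Vdash s_z$ iff $z\le x_k$. By Lemma 10, $y\le a(x_k)$, and the face attached to $k$ has the form $\rho_k\oplus e_k$ with $\rho_k$ a face of $x_k$. We prove (a), with the stronger conclusion $t[k]\in K(y,x_k)$, by induction from the leaves.

The induction hypothesis and (C1) give
$$U[k]\subseteq K(y,x_k),\qquad\rho[k]=\rho_k\cap\bigcap U[k].$$
We claim that $t[k]$ lies in $K(y,x_k)$ and is a $(\sigma(x_k),\rho[k])$-predecessor of $U[k]$.

If (T1) applies, then $t[k]=t[k']=\bigcap U[k]$ for some $k'>k$ with the same valuation. Then $x_{k'}=x_k$, and the claim follows from the induction hypothesis for $k'$. Otherwise, (C2) shows that (T2) applies and selects a node $y'\ge y$. The claim follows because $K(y',x_k)\subseteq K(y,x_k)$.

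Induction on $A$ now gives $A\in t[k]\iff k\Vdash\theta(A)$. For unrestricted variables this is the definition of $\theta$. The other cases are the clauses defining a type and a predecessor, together with the monotonicity of $\sigma$.

(b) We use induction on $|\Phi\setminus t|$, for all $N$ simultaneously. We also arrange that $t[k]=e[k]$ at every node of the tree.

Take $x',\rho,U$ from (C3), and let $\rho$ be a face of $d\in F(x')$. Anchors weakly decrease along the path from $x$ to $x'$, so they are all $\ge y$. Repeated use of Lemma 10(a,c) gives $N'\supseteq N$ over $I$ satisfying $L^+_{(x',d,t)}$. By Lemma 10(b), $\rho\oplus t$ is a face of $D(I,N')$.

For each $u\in U$, the induction hypothesis gives a tree over $(I,N')$. Put these trees above a new root $k$ carrying $N'$ and $\rho\oplus t$. Then
$$\bigcap U[k]=\bigcap U,\qquad\rho[k]=\rho\cap\bigcap U,\qquad e[k]=t\cap\bigcap U=t.$$
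If (T1) applies, then $t[k]=t[k']=e[k']=e[k]$ for some $k'>k$. Otherwise (T2) selects $a(x')=y$ and then chooses $e[k]$. In both cases $t[k]=e[k]=t$.

(c) Apply Lemma 9 to $\circ$ and the set consisting of $\bot$, the auxiliary variables and the subformulas of the $\theta(A)$. Then use (a) and (b). ∎

**Lemma 13.** *For $(A\rhd B)\in\Phi$, $\mathsf{HA}\vdash(\widehat A\rhd\widehat B)\leftrightarrow\pi_{A\rhd B}^\circ$.*

*Proof.* Both sides are $\Pi_2$, so by (C) it suffices to check the equivalence in each model $M$ of $\mathsf{PA}$. Let $M\models L_{\xi,\rho}$, where $\xi=(x,d,e)$. We must show that $M\models\widehat A\rhd\widehat B$ iff $(A\rhd B)\in\rho$.

Suppose $(A\rhd B)\in\rho$. Let $N$ be over $M$, and let $y$ be the level of $M$ in $N$. We have $\tau_x\in M$, and every new move in $N$ occurs at a time $>M$. So $y$ is either $x$ or a gate $(x,d',\rho')$.

In the first case $\rho\subseteq\rho(y)$. In the second case the opening time of $y$ is bounded by an element of $M$. So no new move preceded the passage through $y$, and $d'=d$. If $\rho'\ne\max d$, one fixed request for $\rho'$ is current at all late times in $M$, and hence $\rho'=\rho$. Thus again $\rho\subseteq\rho(y)$.

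By (C4) and Lemma 12(c), $N\models\Box_M\widehat A$ implies $N\models\Box_M\widehat B$. Since $N$ was arbitrary, Lemma 6(b) gives $M\models\widehat A\rhd\widehat B$.

Now suppose $(A\rhd B)\notin\rho$. Let $g=(x,d,\rho)$, or $g=o$ if $x=o$. At all late times in $M$, this gate is open with a fixed opening time $b\in M$. Take the child $z$ given by (C5), and any position $\xi'$ at $z$. Since no further move (M1) occurs,
$$M\models\neg\Box^c\neg(L^+_{\xi'}\wedge\tau_g=b).$$
So some $N$ over $M$ satisfies $L^+_{\xi'}\wedge\tau_g=b$. In $N$ we have $\tau_g\in M$ and $\tau_z>M$, so the level of $M$ is $g$. By Lemma 12(c), $N\models\Box_M\widehat A$ and $N\not\models\Box_M\widehat B$. By Lemma 6(a), $M\not\models\widehat A\rhd\widehat B$. ∎

**End of the proof of Theorem 1.** Put $p^*=\widehat p$ for each variable $p$ in $\Phi$, and $p^*=\bot$ for all other variables. This respects the three sorts, and every value is a propositional combination of $\Pi_2$-sentences. Lemma 13 and induction on $A\in\Phi$ give $\mathsf{HA}\vdash A^*\leftrightarrow\widehat A$.

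The model $\mathbb N$ is at $\xi_0$. So $\mathbb N\models\widehat A$ iff $\theta(A)$ is forced in the one-node tree over $(\mathbb N,\mathbb N)$ carrying $\mathbb N$ and the face $\rho(o)\oplus t_0$. By (C0) and (T2), its node has $t[k]=t_0$. Lemma 12(a) now gives $\mathbb N\models A^*\iff A\in t_0$. ∎

## 7. Iemhoff's conjecture is false

The system $\mathsf{iPH}$ [I] extends intuitionistic propositional logic by the rule $A\to B\,/\,A\rhd B$ and the following schemes.

* **P1.** $(A\rhd B)\wedge(B\rhd C)\to(A\rhd C)$.
* **P2.** $(A\rhd B)\wedge(A\rhd C)\to(A\rhd(B\wedge C))$.
* **Dp.** $(A\rhd B)\to((A\vee C)\rhd(B\vee C))$.
* **4p.** $A\rhd\Box A$.
* **Lp.** $(\Box A\to A)\rhd A$.
* **Mp.** $(A\rhd B)\to((\Box C\to A)\rhd(\Box C\to B))$.
* **Vp.** $(C\to A_{k+1}\vee A_{k+2})\rhd\bigvee_{i=1}^{k+2}(C)(A_i)$, where $C=\bigwedge_{i=1}^k(A_i\to B_i)$.

Here $(C)(\cdot)$ fixes $\bot$ and boxed formulas, commutes with $\wedge$, and sends every other formula $A$ to $C\to A$. The proof below also covers the variant in which it commutes with $\vee$.

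*Proof of Theorem 3.* The sentence $Q=(p\rhd\bot)^*$ is $\Pi_2$. By the formalization of (C), $\mathsf{PA}\vdash\Box\neg\neg Q\to\Box Q$. By (C) itself, $\mathsf{HA}$ proves this implication. So the formula belongs to $\Lambda_{\mathsf{HA}}$.

We construct a model of $\mathsf{iPH}$ that refutes it. Let $W_0=\{a,b,c\}$, with $b<a$ and $b<c$. Obtain $W_{i+1}$ from $W_i$ by adding, for each $U\subseteq W_i$, a new point whose set of strict successors is the upward closure ${\uparrow}U$. Let $W$ be the union of the $W_i$. Add a point $v$ below all of $W$, and a point $w$ incomparable with all other points. Make $p$ true only at $a$, and put
$$R(u)=\emptyset\ \ (u\in W_0),\qquad R(u)=\{b\}\ \ (u\in W\setminus W_0),$$
$$R(v)=\{a,b\},\qquad R(w)=\{v,b\}.$$
Let $u\Vdash A\rhd B$ mean that every point of $R(u)$ forcing $A$ forces $B$. Forcing is persistent, since $u\le u'$ implies $R(u')\subseteq R(u)$. All points of $W_0$ force the same boxed formulas. So do all points of $(W\setminus W_0)\cup\{v\}$.

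The rule and P1, P2, Dp are immediate. The only points that belong to any $R(u)$ are $a,b,v$. Each lies below its own $R$-successors, which gives 4p.

For Lp, the points $a,b$ force every boxed formula. If $v\Vdash\Box A\to A$, then $b\Vdash A$, so $v\Vdash\Box A$ and $v\Vdash A$.

For Mp, let $u\Vdash A\rhd B$, let $u'\in R(u)$ force $\Box C\to A$, and let $u''\ge u'$ force $\Box C$. There is $z\in R(u)$ with $u'\le z\le u''$ that forces the same boxed formulas as $u''$: take $z=b$ if $u'=v$ and $u''\in W_0$, and $z=u'$ otherwise. Then $z$ forces $A$, hence $B$. So $u''\Vdash B$.

For Vp, observe the following. For each $u\in\{a,b,v\}$ and each finite $U\subseteq{\uparrow}u$, there is $x\ge u$ that forces the same boxed formulas as $u$ and satisfies ${\uparrow}x=\{x\}\cup{\uparrow}U$. For $u=a$ or $u=b$, one of $a,b,c$ works. For $u=v$, take $x=v$ if $v\in U$, and a point added for $U$ otherwise.

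Suppose that such a point $u$ forces $C\to A_{k+1}\vee A_{k+2}$ but forces no $(C)(A_i)$. For each subformula $G$ of the $A_i$ with $u\nVdash C\to G$, choose a point above $u$ that forces $C$ but not $G$. Let $U$ be the set of chosen points, and take $x$ as in the observation. Induction on $G$ shows that $u\nVdash(C)(G)$ implies $x\nVdash G$. So $x$ forces no $A_i$. Every point strictly above $x$ forces $C$, and hence so does $x$. But then $x\Vdash A_{k+1}\vee A_{k+2}$, a contradiction.

Thus all theorems of $\mathsf{iPH}$ hold in the model. The formula $p\rhd\bot$ holds throughout $W$ and fails at $v$. Hence both $v$ and $b$ force $\neg\neg(p\rhd\bot)$. Therefore $w\Vdash\Box\neg\neg(p\rhd\bot)$, while $w\nVdash\Box(p\rhd\bot)$. ∎
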